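\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amsfonts,amssymb}

\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\pf}{\textsc{Proof.}\hspace{0.3cm}}
\newcommand{\fin}{\hfill$\square$\medskip}

\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{theorem}{Theorem}

\begin{document}

\title{Heat conduction across a rough random magnetic field}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Heat is conducted along the lines of a random magnetic field with conductivity
one, and across them with conductivity $\kappa$. The field is the sum of a
constant and of a transversal multiscale perturbation with small amplitude
$\eps$ and scaling exponent $h<1/2$. We prove that the effective transversal
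conductivity has a positive limit as $\kappa\to0$, of exact order $\eps^{4}$.
This establishes the predictions of Narayan--Medvedev and of Lazarian for a
class which contains Gaussian and Poisson fields with Kolmogorov scaling.
\end{abstract}

\section{Introduction}

In a magnetized plasma heat flows much more easily along the magnetic field
than across it. If $B$ denotes the field and $\hat B=B/|B|$, the temperature
solves a diffusion equation with conductivity matrix
\begin{equation}
\hat B\otimes\hat B+\kappa I, \label{matrix}
\end{equation}
where $\kappa$ is extremely small. When $B$ is a stationary random field, the
transport over long distances is described by an effective conductivity
$\Lambda$, and one asks how it behaves as $\kappa\to0$. There are two
classical answers. For a smooth field with chaotic lines, Rechester and
Rosenbluth \cite{RR} found
\[
\Lambda\sim\frac{1}{\log(1/\kappa)},
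\]
a law applied to clusters of galaxies in \cite{CC}. For a turbulent field,
with fluctuations at all scales, Narayan and Medvedev \cite{NM} predicted
instead that $\Lambda$ does not tend to zero. In the presence of a strong mean
field, with fluctuations of relative amplitude $\eps$, Lazarian \cite{Laz}
predicted that the conductivity across the mean field is
\begin{equation}
\Lambda\sim\eps^{4},\qquad\text{independently of }\kappa. \label{law}
\end{equation}
These predictions rest on scaling arguments for the separation of field lines
and on simulations, see \cite{LV}, \cite{CM}, \cite{ELV}. We know of no proof
of them for any turbulent field. The mathematical work on (\ref{matrix}), such
as \cite{DGG}, deals with regular fields and their invariant surfaces; see
also \cite{PHH}.

In this paper we prove (\ref{law}), with matching upper and lower bounds, for
the fields $B=(\eps b,1)$ in which $b$ is a sum of independent rescaled copies
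of a smooth isotropic field with finite range of dependence. The copy at scale
$\ell$ has amplitude $\ell^{h}$, and any $0<h<1/2$ is allowed, in particular
the Kolmogorov value $1/3$. The model is kinematic: the field is prescribed,
it does not solve the equations of magnetohydrodynamics, and its eddies do not
have the scale dependent elongation assumed in \cite{NM}, \cite{Laz}. We need
$\eps$ to be smaller than a constant, so the case without mean field is not
covered.

The mechanism is the non-uniqueness of the integral curves of a rough field,
or spontaneous stochasticity \cite{BGK}. It is well understood in the
Kraichnan model, where the field is Gaussian and white in time \cite{LJR}, and
where it leads to anomalous dissipation and regularization of passive scalars
\cite{Rowan}, \cite{GGM}, \cite{DGP}. Outside this model let us mention the
correlated variants in \cite{Rowan}, the deterministic constructions
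\cite{AV}, \cite{JS}, and the works \cite{ABK}, \cite{CHR} on rough random
flows.

Two difficulties separate (\ref{law}) from the theory of the Kraichnan model.
First, our field is continuous and correlated along the mean field, which
plays the role of time, so the second moments of a transported scalar satisfy
no closed equation. We show that Yaglom's balance for the structure function
closes up to an error which is small uniformly in the scale. This gives an
analogue of the regularization estimates of \cite{GGM}, \cite{DGP}. The
expansion behind it is in the tradition of Kesten and Papanicolaou \cite{KP}.
Second, the temperature which realizes $\Lambda$ depends on the whole field,
so estimates for data independent of the field do not apply to it. We use
Nash's argument \cite{Nash} to pass to a bound on the fundamental solution,
from which we get a local inequality valid for all functions at once, and then
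we conclude by percolation.

\subsection{Preliminary remarks on a single scale\label{single}}

This subsection is informal. Let $z$ be the coordinate along the mean field
and $x\in\R^{2}$ the transversal one, so that field lines solve
$dx/dz=\eps b(x,z)$. An eddy of size $\ell$ and amplitude $\ell^{h}$ displaces
a line by $\eps\ell^{1+h}$, much less than $\ell$. Successive eddies are
independent, hence those of size $\ell$ make the line diffuse with diffusivity
$\eps^{2}\ell^{1+2h}$. They double the distance between two lines at distance
$\ell$ over a length
\[
\eps^{-2}\ell^{1-2h}.
\]
The sum of these lengths over the dyadic scales $\ell\leq1$ is finite exactly
when $h<1/2$. In that case two lines which start arbitrarily close should be
at distance one after a length of order $\eps^{-2}$.

\section{The random field}

\subsection{Construction\label{constr}}

Let $\psi(x,z)$ be a real random field on $\R^{2}\times\R$, of class $C^{5}$,
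such that:

\begin{enumerate}
\item[(A1)] its law is invariant under translations, rotations of $x$, and
$\psi\mapsto-\psi$;

\item[(A2)] its restrictions to two sets at distance at least one are
independent;

\item[(A3)] its $C^{5}$ norm on the unit ball has moments of all orders;

\item[(A4)] the function $\Psi(x)=\int_{\R}\E[\psi(0,0)\psi(x,z)]\,dz$ is not
identically zero.
\end{enumerate}

Fix $0<h<1/2$, set $\ell_{k}=2^{-k}$ and let $\psi_{k}$, $k\geq0$, be
independent copies of $\psi$. With $\nabla^{\perp}=(-\partial_{2},\partial_{1})$
we define
\begin{equation}
b(x,z)=\sum_{k\geq0}\ell_{k}^{h}\,(\nabla^{\perp}\psi_{k})
\Big(\frac{x}{\ell_{k}},\frac{z}{\ell_{k}}\Big),\qquad B=(\eps b,1).
\label{field}
\end{equation}
We call the terms of the series \emph{layers}. By (A3) the series converges
locally uniformly a.s. The field $B$ is stationary, divergence free, and has
finite range of dependence.

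The constants $c,C$ depend only on $h$ and on the law of $\psi$, unless
otherwise indicated, and $\eps$ is always assumed small. We write $o(1)$ for a
quantity which tends to zero with $\eps$, uniformly in all the other
parameters. The norm of $L^{p}(\Omega)$ is $\Vert\cdot\Vert_{p}$.

\subsection{Rescaling and truncation}

We use $t=\eps^{2}z$ as a time variable. Then
\begin{equation}
\partial_{z}+\eps b\cdot\nabla_{x}=\eps^{2}\D,\qquad
\D=\partial_{t}+v\cdot\nabla_{x},\qquad v(t,x)=\eps^{-1}b(x,t/\eps^{2}).
\label{rescale}
\end{equation}
It is convenient to have deterministic bounds on the layers. Set
\[
\gamma=\frac{h^{2}}{20},\qquad\eta=\frac{\gamma(1-2h)}{8},\qquad
\beta=h-\eta,\qquad M(r)=\big(\eps(r\wedge1)\big)^{-\eta},
\]
and $M_{k}=M(\ell_{k})$. Take the indicator of the set of those $a\in\R^{3}$
for which $\Vert\psi_{k}\Vert_{C^{5}(B(a,1))}\leq M_{k}$, and let $\chi_{k}$ be
its convolution with a fixed smooth radial probability density supported in
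the unit ball. The field $\tilde\psi_{k}=\chi_{k}\psi_{k}$ has $C^{5}$ norm at
most $CM_{k}$. It satisfies (A1), (A2) with $5$ in place of $1$, and (A3)
uniformly in $k$ and $\eps$. Put
\[
u_{k}(t,x)=\eps^{-1}\ell_{k}^{h}\,(\nabla^{\perp}\tilde\psi_{k})
\Big(\frac{x}{\ell_{k}},\frac{t}{\eps^{2}\ell_{k}}\Big),\qquad
u^{N}=\sum_{k=0}^{N}u_{k},\qquad u^{-1}=0,
\]
\[
\tau_{k}=5\eps^{2}\ell_{k},\qquad
q_{k}=\eps\ell_{k}^{h}M_{k}=\eps^{1-\eta}\ell_{k}^{\beta}.
\]
Thus $u_{k}$ is centered, its range of dependence in time is at most
$\tau_{k}$, and $|\nabla^{j}u_{k}|\leq Cq_{k}\ell_{k}^{1-j}/\tau_{k}$ for
$j\leq3$. Summing over the layers,
\begin{equation}
|u^{N}|\leq C\eps^{-1-\eta},\quad
|u^{N}(t,x)-u^{N}(t',x')|\leq C\eps^{-1-\eta}
\big(|x-x'|+\eps^{-2}|t-t'|\big)^{\beta}. \label{holder}
\end{equation}

\subsection{Pairs of trajectories\label{pairs}}

Let $N\geq0$, $-1\leq N'\leq N$ and $\nu\in\{0,\ell_{N}^{1+2h}\}$. With two
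independent planar Brownian motions, independent of the field, consider
\[
dX_{t}=u^{N}(t,X_{t})\,dt+\sqrt{2\nu}\,dW_{t},\qquad
dY_{t}=u^{N'}(t,Y_{t})\,dt+\sqrt{2\nu}\,dW'_{t}.
\]
The drift of $R=X-Y$ is $\sum_{k\leq N}\delta_{k}(t,X_{t},R_{t})$, where
\[
\delta_{k}(t,x,y)=u_{k}(t,x)-1_{k\leq N'}\,u_{k}(t,x-y).
\]
Let $\F_{t}$ be the filtration of the $u_{k}$ and of $W,W'$. We shall use the
following property.

\begin{enumerate}
\item[(I)] If $s$ is a finite stopping time, the field
$(u_{k}(s+\tau_{k}+t,\cdot))_{t\geq0}$ has the law of
$(u_{k}(t,\cdot))_{t\geq0}$. It is independent of the $\sigma$-field generated
by $\F_{s}$, by the other layers at all times, and by $W,W'$.
\end{enumerate}

This is clear when $s$ takes countably many values, and follows in general by
approximating $s$ from above.

We call a length $r>0$ \emph{admissible} if $r\geq\ell_{N}$ whenever $\nu>0$,
and $r\geq\ell_{N'+1}$ whenever $N'<N$. Any larger length is then admissible.
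For admissible $r$ we write $r_{\ast}=r\vee\ell_{N}$,
$m_{k}=\ell_{k}\wedge r$ and
\[
A_{k}=\frac{q_{k}m_{k}}{\tau_{k}r},\qquad
L=L(r)=M(r_{\ast})\,r_{\ast}^{h-1/2},\qquad
\Theta(r)=r^{1-2h}\vee r^{2}.
\]
The function $L$ is nonincreasing. For $|y|\leq16r$, and for all $y$ if
$\ell_{k}\leq r$,
\begin{equation}
|\nabla_{x}^{i}\nabla_{y}^{j}\delta_{k}|\leq
CrA_{k}\ell_{k}^{-i}m_{k}^{-j},\qquad i+j\leq2. \label{delta}
\end{equation}
By (A3), the same bound holds in $L^{2}(\Omega)$ with $A_{k}/M_{k}$ in place of
$A_{k}$. The following sums, over $k\leq N$, are geometric:
\begin{equation}
\begin{split}
&\sum A_{k}\sqrt{\tau_{k}}\leq CL,\qquad\sum A_{k}q_{k}\leq CL^{2},\\
&\sum A_{k}\tau_{k}\leq C\eps^{1-\eta},\qquad
\sum\ell_{k}^{2h-1}\frac{m_{k}}{r}\leq Cr_{\ast}^{2h-1}.
\end{split}
\label{sums}
\end{equation}
Finally, the relative diffusivity produced by the layer $k$ is the matrix
\[
D_{k}(y)=\frac12\int_{\R}
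\E\big[\delta_{k}(0,0,y)\otimes\delta_{k}(t,0,y)\big]\,dt.
\]
For $|y|\leq4r$ we have $|D_{k}(y)|\leq C\ell_{k}^{2h-1}m_{k}^{2}$, hence
\begin{equation}
|D_{k}(y)|\leq Cr^{2}A_{k},\qquad
\nu+\sum_{k\leq N}|D_{k}(y)|\leq\frac{Cr^{2}}{\Theta(r_{\ast})}.
\label{Dbound}
\end{equation}

\section{The effective conductivity}

For $\kappa>0$ the matrix (\ref{matrix}) is stationary, ergodic and uniformly
elliptic, so the classical theory of homogenization applies \cite{JKO}. The
homogenized conductivity in the direction $x_{1}$ is
\begin{equation}
\Lambda(\eps,\kappa)=\inf_{f}\,
\E\big[(\hat B\cdot\nabla f)^{2}+\kappa|\nabla f|^{2}\big]. \label{var}
\end{equation}
Here the gradient is in $(x,z)$, and the infimum is over the random functions
$f$ of class $C^{1}$ such that $f-x_{1}$ is jointly stationary with the
$\psi_{k}$ and is bounded, together with its gradient, by a deterministic
constant. We call them \emph{test functions}. By (A1) all transversal
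directions give the same value. Formula (\ref{var}) also defines
$\Lambda(\eps,0)$, and $\Lambda(\eps,\kappa)$ decreases to $\Lambda(\eps,0)$ as
$\kappa$ decreases to zero.

\subsection{The main result}

\begin{theorem}
\label{main}Assume (A1)--(A4) and $0<h<1/2$. There are constants
$\eps_{0},c,C>0$ such that, for every $0<\eps\leq\eps_{0}$,
\[
c\,\eps^{4}\leq\lim_{\kappa\to0}\Lambda(\eps,\kappa)\leq C\eps^{4}.
\]
In particular $\Lambda(\eps,\kappa)\geq c\,\eps^{4}$ for all $\kappa>0$.
\end{theorem}

Notice that $\kappa$ tends to zero at fixed $\eps$. The proof occupies
sections \ref{proof} and \ref{aux}.

The exponent can be guessed as follows. A particle which diffuses along a
single field line keeps retracing its steps, and produces no transversal
diffusion. But by section \ref{single} it should lose track of its line after
moving by $\eps^{-2}$ in the direction $z$, which takes a time $\eps^{-4}$. In
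this time it has moved transversally by a length of order one, and this step
is not retraced.

\subsection{Example: fields with Kolmogorov scaling}

Let $\varphi$ be a smooth radial function on $\R^{3}$, supported in the ball
of radius $1/2$, with $\int\varphi\neq0$. Its convolution $\psi$ with white
noise satisfies (A1)--(A4). The field $b$ is then Gaussian, and
$\E|b(x,0)-b(0,0)|^{2}$ is of order $|x|^{2h}$ for small $x$. For $h=1/3$ this
is the two-thirds law.

A non Gaussian example is a Poisson gas of eddies,
\[
b(a)=\sum_{\alpha}\rho_{\alpha}^{h}\,(\nabla^{\perp}\varphi_{\alpha})
\Big(\frac{a-a_{\alpha}}{\rho_{\alpha}}\Big),\qquad a\in\R^{3}.
\]
The centers and sizes $(a_{\alpha},\rho_{\alpha})$ form a Poisson process on
$\R^{3}\times(0,1]$ with intensity $da\,\rho^{-4}d\rho$; for $h=1/3$ these are
the weights used for vortex filaments in \cite{FG}. The profiles
$\varphi_{\alpha}$ are i.i.d., supported in the ball of radius $1/2$, with all
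moments of the $C^{5}$ norm finite. Their law is invariant under rotations of
$x$ and change of sign, and $\int\varphi_{\alpha}(\cdot,z)dz$ is not a.s.
zero. Grouping the eddies with $\ell_{k+1}<\rho_{\alpha}\leq\ell_{k}$ we get a
field of the form (\ref{field}), and Theorem \ref{main} applies.

\section{Proof of Theorem \ref{main}\label{proof}}

Both bounds rely on the estimates for pairs of trajectories proved in section
\ref{aux}, which does not depend on the present one. Lemma \ref{drift} there
says that each layer acts on $R$ as the operator $D_{k}:\nabla^{2}$, up to a
small error. Corollary \ref{escape} says that $|R|$ needs a time of order
$\Theta(r_{\ast})$ to pass from $r$ to $2r$. From now on $\nabla$ acts on
transversal variables only.

\subsection{Lower bound}

Take $N'=N$ and $\nu=\ell_{N}^{1+2h}$. All estimates will be uniform in $N$.
We begin with the total relative diffusivity $D=2\nu I+\sum_{k\leq N}D_{k}$.

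\begin{lemma}
\label{radial}There is a function $d$ such that, for radial $G$ and $r=|y|$,
\[
D(y):\nabla^{2}G(y)=r^{-1}\big(r\,d(r)\,G'(r)\big)'.
\]
For $r\geq\ell_{N}$ it satisfies
$c(r\wedge1)^{1+2h}\leq d(r)\leq C(r\wedge1)^{1+2h}$ and
$r|d'(r)|+r^{2}|d''(r)|\leq Cd(r)$.
\end{lemma}

\pf Define $\Psi_{k}$ from $\tilde\psi_{k}$ as in (A4). It is radial, positive
definite and supported in $|x|\leq5$. Write
$\Psi_{k}(x)=\int e^{i\xi\cdot x}\hat\Psi_{k}(\xi)d\xi$. Then
\[
D_{k}(y)=\ell_{k}^{1+2h}\int\big(1-\cos(\xi\cdot y/\ell_{k})\big)\,
\xi^{\perp}\otimes\xi^{\perp}\,\hat\Psi_{k}(\xi)\,d\xi.
\]
This matrix is divergence free and has $y$ as an eigenvector. The formula
follows, with
\[
d(r)=2\nu+\sum_{k\leq N}\ell_{k}^{1+2h}g_{k}(r/\ell_{k}),\qquad
g_{k}(\rho)=\int(1-\cos\rho\xi_{1})\,\xi_{2}^{2}\,\hat\Psi_{k}(\xi)\,d\xi.
\]
We have $g_{k}(0)=g_{k}'(0)=0$, and $g_{k}$ is constant on $[5,\infty)$. As
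$\eps\to0$ it converges in $C^{2}$, uniformly in $k$, to the function $g$
defined in the same way from $\Psi$. By (A4), $g>0$ on $(0,\infty)$ and
$g''(0)>0$. Hence $g_{k}(\rho)$ is comparable to $\rho^{2}\wedge1$, and the
bounds follow by summing over $k$. \fin

Let $P_{t}(x,x')$ be the fundamental solution, from time $0$, of
\begin{equation}
\partial_{t}\theta+u^{N}\cdot\nabla\theta=\nu\Delta\theta. \label{ad}
\end{equation}
It is a doubly stochastic kernel. Fix a cutoff $\xi_{0}$, and let
$\theta(t,x)$ be the function
$\xi\mapsto\int P_{t}(x,x')e^{i\xi\cdot x'}dx'$, seen as an element of
$L^{2}(\{|\xi|\leq\xi_{0}\})$, whose norm we denote by $|\cdot|$. This is a
bounded classical solution of (\ref{ad}) with values in a Hilbert space. By
(A1) the quantities
\[
\En(t)=\E|\theta(t,x)|^{2},\qquad S(t,y)=\E|\theta(t,x)-\theta(t,x-y)|^{2}
\]
do not depend on $x$, and $S$ is radial. Moreover
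$\En'=-2\nu\E|\nabla\theta|^{2}$. If $\mu_{t}$ is the spectral measure of
$\theta(t,\cdot)$, then $\En(t)$ is its mass and
$S(t,y)=2\int(1-\cos\xi\cdot y)\mu_{t}(d\xi)$. For a Schwartz function $g$,
Plancherel's theorem gives
\[
\int|\hat g|^{2}d\mu_{t}=\E\Big|\int g\,\theta(t,\cdot)\Big|^{2}
\leq(2\pi)^{2}\,\E\Vert P_{t}^{\ast}g\Vert_{L^{2}}^{2}
\leq\int|\hat g|^{2}d\xi,
\]
where $\hat g(\xi)=\int g(x)e^{i\xi\cdot x}dx$. Therefore
\begin{equation}
\mu_{t}(d\xi)\leq d\xi. \label{white}
\end{equation}
The next estimate is the basic one.

\begin{lemma}
\label{smoothing}There is a constant $C$ such that, for any $r_{0}\geq1$,
$\eps\leq\eps_{0}(r_{0})$, $0<r\leq r_{0}$ and $t_{1}\geq0$,
\[
\int_{t_{1}}^{\infty}\!\!\int\big(r^{2}|\xi|^{2}\wedge1\big)\,\mu_{t}(d\xi)\,dt
\leq C\,\Theta(r)\,\En(t_{1}).
\]
\end{lemma}

\pf If $r\leq\ell_{N}$, the energy identity bounds the left side by
$r^{2}\En(t_{1})/2\nu\leq r^{1-2h}\En(t_{1})$. We shall go up from
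$\ell_{N}$ by doubling the scale.

Let $r\geq\ell_{N}$, and let $G$, $F_{k}=\delta_{k}\cdot\nabla G$,
$\lambda_{k}$ and $e_{k}$ be as in Lemma \ref{drift}. The function
$w=|\theta(t,x)-\theta(t,x')|^{2}$ solves
\[
\big(\partial_{t}+u^{N}(t,x)\cdot\nabla_{x}+u^{N}(t,x')\cdot\nabla_{x'}
-\nu\Delta_{x}-\nu\Delta_{x'}\big)w=-\zeta,
\]
where $\zeta=2\nu|\nabla\theta(t,x)|^{2}+2\nu|\nabla\theta(t,x')|^{2}$ has mean
$-2\En'(t)$. Denote by $\langle\cdot\rangle$ the expectation followed by the
integral in $y=x-x'$. We can integrate by parts under
$\langle\cdot\rangle$, because derivatives in $x$ at fixed $y$ of stationary
fields have mean zero. Hence
\begin{equation}
\frac{d}{dt}\int GS\,dy=\sum_{k\leq N}\langle wF_{k}\rangle(t)
+2\nu\int S\Delta G\,dy+2\En'\int G\,dy. \label{yaglom}
\end{equation}

To evaluate $\langle wF_{k}\rangle(t)$ we go back to the time
$s=t-\lambda_{k}$, assuming $s\geq t_{1}$. For $s\leq t'\leq t$ let
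$U(t',x,x')$ be the mean of $F_{k}(t,X_{t},R_{t})$ over the Brownian motions,
when the pair starts from $(x,x')$ at time $t'$. It solves the equation dual
to that of $w$, so
\[
\langle wF_{k}\rangle(t)=\langle wU\rangle(s)
-\int_{s}^{t}\langle\zeta U\rangle(t')\,dt'.
\]
The functions $w$ and $\zeta$ are adapted. By Lemma \ref{drift},
\[
\Big|\langle wU\rangle(s)-\int S(s,y)\,D_{k}:\nabla^{2}G\,dy\Big|
\leq e_{k}\int S(s,y)\,\varpi(y)\,dy,
\]
where $\varpi(y)=(1+|y|/r)^{-6}$. By (\ref{tail}) and $|F_{k}|\leq CA_{k}$ we
have $|\E[U(t')|\F_{t'}]|\leq CA_{k}\varpi(y)$. So the term with $\zeta$ is at
most $Cr^{2}A_{k}(\En(s)-\En(t))$ in absolute value, and its integral in $t$
is at most $Cr^{2}A_{k}\tau_{k}\En(t_{1})$. The same bound holds for the
integrals of $\langle wF_{k}\rangle$ and of $\int S\,D_{k}:\nabla^{2}G$ over
any time interval of length $\lambda_{k}$ after $t_{1}$, by (\ref{Dbound}) and
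$S\leq4\En$.

Now integrate (\ref{yaglom}) over $[t_{1},t_{2}]$ and put
$\bar S=\int_{t_{1}}^{t_{2}}S\,dt$. Using (\ref{sums}) we obtain
\begin{equation}
\Big|\int\bar S\,D:\nabla^{2}G\,dy\Big|\leq Cr^{2}\En(t_{1})
+o(1)\,r^{2h-1}\int\bar S\,\varpi\,dy. \label{balance}
\end{equation}
Let $\chi$ be a smooth probability density supported in $[1,2]$, and
\[
\Sigma(r)=\int\bar S(r\rho)\chi(\rho)\,d\rho,\qquad
\phi(\rho)=\int_{\rho/2}^{\rho}\chi.
\]
The average of $1-\cos\xi\cdot y$ over the circles $|y|=r\rho$, with weight
$\chi(\rho)$, is comparable to $r^{2}|\xi|^{2}\wedge1$. Thus $\Sigma(r)$ is
comparable to the integral in the statement restricted to $[t_{1},t_{2}]$, and
$\bar S(y)\leq C(1+|y|/r)^{2}\Sigma(r)$. Choose the radial function $G$ which
vanishes for $|y|\geq4r$ and satisfies
\[
G'(\rho)=-\frac{d(r)\,\phi(\rho/r)}{\rho\,d(\rho)}.
\]
By Lemma \ref{radial}, a fixed multiple of $G$ satisfies the assumptions of
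Lemma \ref{drift}, and
\[
\int\bar S\,D:\nabla^{2}G\,dy=2\pi d(r)\big(\Sigma(2r)-\Sigma(r)\big).
\]
For $\ell_{N}\leq r\leq r_{0}$, (\ref{balance}) therefore gives
\[
\Sigma(2r)\leq\big(1+o(1)r_{0}^{2}\big)\Sigma(r)+C\Theta(r)\En(t_{1}).
\]
For small $\eps$ the first factor is at most $2^{(1-2h)/2}$, while
$\Theta(2r)\geq2^{1-2h}\Theta(r)$. Iterating from $r=\ell_{N}$ we get
$\Sigma(r)\leq C\Theta(r)\En(t_{1})$ for all dyadic $r\in[\ell_{N},2r_{0}]$.
The claim follows by monotonicity in $r$, letting $t_{2}\to\infty$. \fin

Recall that $P_{T}(x,\cdot)$ is the density of $\check X_{T}$, where
\[
d\check X_{s}=-u^{N}(T-s,\check X_{s})\,ds+\sqrt{2\nu}\,dW_{s},\qquad
\check X_{0}=x.
\]

\begin{lemma}
\label{kernel}If $T$ is large, $\eps\leq\eps_{0}(T)$, $|x-x'|\leq1$ and $H>0$,
then
\[
\E\Vert P_{T}(x,\cdot)-P_{T}(x',\cdot)\Vert_{L^{2}}^{2}\leq\frac{C}{T^{2}},
\qquad
\PP\Big(\sup_{s\leq T}|\check X_{s}-x|\geq H\Big)\leq2e^{-cH/\sqrt T}.
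\]
\end{lemma}

\pf Given $t_{1}$, let $r^{2}=4\pi/\En(t_{1})$. By (\ref{white}), as long as
$\En(t)\geq\En(t_{1})/2$, the set $\{|\xi|\geq1/r\}$ has $\mu_{t}$-measure at
least $\En(t_{1})/4$. By Lemma \ref{smoothing}, if $r\leq r_{0}$, the energy
is halved within a time $C\Theta(r)$. Summing over successive halvings, it is
below $4\pi/r_{0}^{2}$ after a time $Cr_{0}^{2}$, whatever $\xi_{0}$ is. With
$r_{0}=c\sqrt T$ we get $\En(T/2)\leq C/T$. Lemma \ref{smoothing} with $r=1$
then gives
\[
\int_{T/2}^{T}S(t,x-x')\,dt\leq\frac{C}{T}.
\]
As $\xi_{0}\to\infty$ the integrand increases to
$(2\pi)^{2}\E\Vert P_{t}(x,\cdot)-P_{t}(x',\cdot)\Vert_{L^{2}}^{2}$. This is
nonincreasing in $t$: by stationarity we may keep the final time fixed and
move the initial time back, which composes the kernel with a contraction of
$L^{2}$. The first bound follows.

The field reversed in time is of the same kind as the original one. Apply
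Corollary \ref{escape} to it, with $N'=-1$, $R_{s}=0$, $t=T$ and
$r=C_{1}\sqrt T$. Here $Y$ is a Brownian motion with $\nu\leq1$. For $C_{1}$
large and $\eps$ small, the conditional probability that $\check X$ moves by
$3r$ within a time $T$ after a stopping time is then at most $1/2$. Iteration
gives the second bound. \fin

We now deduce a local inequality valid for all functions. Set $H=T^{3/5}$ and
$Q_{j}=Hj+[0,H]^{2}$ for $j\in\mathbb{Z}^{2}$. For an edge $e=\{j,j'\}$ of
$\mathbb{Z}^{2}$ let $Q_{e}=Q_{j}\cup Q_{j'}$, and let $Q_{e}^{\ast}$ be its
$H$-neighborhood. Given a function $f(t,x)$, let $f_{[j]}$ be the smallest
median of $f(T,\cdot)$ on $Q_{j}$.

\begin{lemma}
\label{good}Given $p<1$, for $T$ large and $\eps\leq\eps_{0}(T,p)$ there are
events $\mathcal{G}_{e}$ of probability at least $p$ with the following
properties. Each depends only on the layers within distance $2$ of
$Q_{e}^{\ast}\times\R$. On $\mathcal{G}_{e}$ we have $\eps^{2}|v|\leq1$ in
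$[0,T]\times Q_{e}^{\ast}$, and for every $f$ of class $C^{1}$
\begin{equation}
|f_{[j]}-f_{[j']}|^{2}\leq C(T)\int_{0}^{T}\!\!\int_{Q_{e}^{\ast}}|\D f|^{2}.
\label{local}
\end{equation}
\end{lemma}

\pf Let $\Pi$ be the set of pairs $x,x'\in Q_{e}$ with $|x-x'|\leq1$, and let
$[g]$ be the norm of $g(x)-g(x')$ in $L^{2}(\Pi)$. Clearly
$[g]\leq2\sqrt\pi\Vert g\Vert_{L^{2}(Q_{e})}$. If $E\subset Q_{e}$ and
$Q_{e}\setminus E$ both have area at least $H^{2}/2$, then
\begin{equation}
[1_{E}]\geq c_{0}\sqrt H. \label{iso}
\end{equation}
Indeed, cutting the segment from $x$ to $x'$ into $n=\lceil3H\rceil$ equal
parts and changing variables, we get
$H^{4}/2\leq\iint_{Q_{e}\times Q_{e}}|1_{E}(x)-1_{E}(x')|\leq n^{3}[1_{E}]^{2}$.

Let $P^{e}(x,\cdot)$ be the density at time $T$ of $\check X$ killed when it
leaves $Q_{e}^{\ast}$, and let $\alpha(x)$ be the killing probability, given
the field. Put
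\[
\Delta(x,x')=\Vert P^{e}(x,\cdot)-P^{e}(x',\cdot)\Vert_{L^{1}}
+\alpha(x)+\alpha(x').
\]
This is at most
$CH\Vert P_{T}(x,\cdot)-P_{T}(x',\cdot)\Vert_{L^{2}}+2\alpha(x)+2\alpha(x')$.
By Lemma \ref{kernel},
\[
\E\Vert\Delta\Vert_{L^{2}(\Pi)}^{2}\leq
CH^{2}\big(H^{2}T^{-2}+e^{-cH/\sqrt T}\big)\leq CHT^{-1/5}.
\]
So, with probability at least $1-CT^{-1/5}$,
\begin{equation}
\Vert\Delta\Vert_{L^{2}(\Pi)}\leq\tfrac14c_{0}\sqrt H\qquad
\text{for infinitely many }N. \label{io}
\end{equation}
Let $\mathcal{G}_{e}$ be the event that (\ref{io}) holds and that, for each
$k$, the $C^{5}$ norm of $\psi_{k}$ is at most $M_{k}$ within distance $2$ of
the region which corresponds to $[0,T]\times Q_{e}^{\ast}$. This region is
covered by $C(T)\eps^{-2}\ell_{k}^{-3}$ unit balls. By (A3), the probability
that the second condition fails tends to zero with $\eps$. On
$\mathcal{G}_{e}$ no layer is truncated in $[0,T]\times Q_{e}^{\ast}$, so there
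$u^{N}\to v$ uniformly and $\eps^{2}|v|\leq C\eps^{1-\eta}\leq1$.

Fix a realization in $\mathcal{G}_{e}$ and a smooth $F(t,x)$ with values in
$[0,1]$. Apply It\^o's formula to $F(T-s,\check X_{s})$ up to the exit from
$Q_{e}^{\ast}$. The terms which contain $\nu$ or $v-u^{N}$ contribute an
amount $\omega_{N}$ which tends to zero as $N\to\infty$. Thus
\[
\Big|F(T,x)-\int P^{e}(x,\cdot)F(0,\cdot)\Big|\leq\alpha(x)+J(x)+\omega_{N},
\]
where $J(x)$ is the mean over $W$ of
$\int_{0}^{T}(1_{Q_{e}^{\ast}}|\D F|)(T-s,\check X_{s})\,ds$. Since $\check X$
preserves Lebesgue measure, $\Vert J\Vert_{L^{2}}\leq\sqrt T\Vert\D F\Vert$,
with the last norm taken in $L^{2}([0,T]\times Q_{e}^{\ast})$. By (\ref{io}),
\begin{equation}
[F(T,\cdot)]\leq\tfrac14c_{0}\sqrt H+2\sqrt{\pi T}\,\Vert\D F\Vert.
\label{allF}
\end{equation}
By mollification this holds for $F$ of class $C^{1}$.

Suppose $f_{[j]}<f_{[j']}$ and divide the interval between them into $n$ equal
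open intervals. The preimage of one of them under $f(T,\cdot)$ has area at
most $2H^{2}/n$ in $Q_{e}$. Let $F=\phi(f)$, where $\phi$ is smooth, rises
from $0$ to $1$ within that interval, and
$|\phi'|\leq2n/(f_{[j']}-f_{[j]})$. The set $E=\{x\in Q_{e}:F(T,x)=1\}$
satisfies (\ref{iso}), and $[F(T,\cdot)-1_{E}]^{2}\leq8\pi H^{2}/n$. For $n$ a
large multiple of $H$ we get $[F(T,\cdot)]\geq\frac34c_{0}\sqrt H$. Comparison
with (\ref{allF}) proves (\ref{local}). \fin

To conclude, call $e$ open when $\mathcal{G}_{e}$ occurs. This is a bond
percolation on $\mathbb{Z}^{2}$ whose range of dependence is bounded by an
absolute constant. We use two known facts. If $p$ is close enough to one, such
a process dominates independent percolation with parameter $3/4$ \cite{LSS}.
In the latter, with probability tending to one as $n\to\infty$, the rectangle
$[0,n+1]\times[0,n]$ has at least $cn$ edge-disjoint open crossings from left
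to right \cite[Lemma 11.22]{Gr}. Fix such a $p$, and then $T$.

Let $f$ be a test function, written in the variables $(t,x)$. Since $f-x_{1}$
is bounded, for large $n$ the medians change by at least $n$ along each
crossing. The rectangle has at most $Cn^{2}$ edges. By the Cauchy--Schwarz
inequality and (\ref{local}), summing over its open edges,
\[
cn^{2}\leq\E\sum_{\{j,j'\}\text{ open}}|f_{[j]}-f_{[j']}|^{2}
\leq C(T)\,n^{2}\,\E\big[|\D f|^{2}1_{\eps^{2}|v|\leq1}\big].
\]
Where $\eps^{2}|v|\leq1$ we have $|B|^{2}\leq2$. By (\ref{rescale}), the first
term of (\ref{var}) is at least $\frac12\eps^{4}|\D f|^{2}$ there. Hence
$\Lambda(\eps,0)\geq c\,\eps^{4}$, which is the lower bound.

\subsection{Upper bound}

We build a test function by averaging $x_{1}$ along field lines, adding one
layer at a time and averaging over shorter and shorter intervals. Now
$\nu=0$. Let $\Phi_{s,t}^{k}$ be the flow of $u^{k}$, let
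$\D_{k}=\partial_{t}+u^{k}\cdot\nabla$, and set $t_{k}=c_{1}\ell_{k}^{1-h}$.

\begin{lemma}
\label{flow}If $c_{1}$ and $\eps$ are small, then for all $k\geq0$, $s$,
$t\leq t_{k}$ and $x,x'$,
\[
\E\big[\,|\Phi_{s,s+t}^{k}x-\Phi_{s,s+t}^{k}x'|^{4}\,\big|\,\F_{s}\big]
\leq\big(1+C\ell_{k}^{h/16}\big)|x-x'|^{4},
\]
\[
\Vert\Phi_{s,s+t}^{k}x-\Phi_{s,s+t}^{k-1}x\Vert_{4}\leq C\ell_{k}.
\]
\end{lemma}

\pf Use Corollary \ref{escape} with $N=k$. For every admissible $r$ we have
$t\,r_{\ast}^{2h-1}\leq c_{1}\ell_{k}^{h}$ and
$L\sqrt t\leq M_{k}\ell_{k}^{h/2}$. Bounding the minimum in that corollary by
the geometric mean, we see that its right side is at most $a_{k}r^{2}$, where
$a_{k}=2^{-10}\ell_{k}^{h/8}$. In particular $|R|$ passes from at most $r$ to
$2r$ within a time $t$ with conditional probability at most $a_{k}$. Starting
again at these stopping times, it reaches $2^{n}r$ with conditional
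probability at most $a_{k}^{n}$.

With $N'=k-1$ and $r=\ell_{k}$ this gives the second bound. For the first take
$N'=k$ and $r=|x-x'|$. On the event that $|R|$ does not reach $2r$ we have
$|R_{s+t}|^{4}\leq r^{4}+Cr^{3}|R_{s+t}-R_{s}|$, which contributes at most
$(1+C\sqrt{a_{k}})r^{4}$. The complement contributes at most
$\sum_{n\geq1}2^{4(n+1)}a_{k}^{n}r^{4}\leq Ca_{k}r^{4}$. \fin

Define $f_{-1}(t,x)=x_{1}$ and
\[
f_{k}(t,x)=\frac{1}{t_{k}}\int_{0}^{t_{k}}
f_{k-1}\big(t+s,\Phi_{t,t+s}^{k}x\big)\,ds.
\]
Each $f_{k}$ is a test function. It is an average of first coordinates of
compositions of the flows $\Phi^{k},\dots,\Phi^{0}$, taken over consecutive
time intervals. By Lemma \ref{flow} and successive conditioning,
$\Vert f_{k}(t,x)-f_{k}(t,x')\Vert_{4}\leq C|x-x'|$. Hence
$\Vert\nabla f_{k}\Vert_{4}\leq C$, uniformly in $k$.

Write $x^{k}=\Phi_{t,t+t_{k}}^{k}x$ and $x^{k-1}=\Phi_{t,t+t_{k}}^{k-1}x$.
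Differentiating along $\Phi^{k}$,
\begin{align*}
t_{k}\,\D_{k}f_{k}(t,x)&=f_{k-1}(t+t_{k},x^{k})-f_{k-1}(t,x)\\
&=\int_{0}^{t_{k}}(\D_{k-1}f_{k-1})\big(t+s,\Phi_{t,t+s}^{k-1}x\big)\,ds\\
&\qquad+f_{k-1}(t+t_{k},x^{k})-f_{k-1}(t+t_{k},x^{k-1}).
\end{align*}
The flows preserve area and have bounded stationary displacements. So a
stationary field evaluated at the image of $x$ has the same law as at a fixed
point, as one sees by averaging over $x$ in a large square. The integral
therefore has norm at most $t_{k}\Vert\D_{k-1}f_{k-1}\Vert_{2}$ in
$L^{2}(\Omega)$. For the last line use the inequality
\[
|g(x)-g(x')|\leq C|x-x'|\big(\mathcal{M}|\nabla g|(x)
+\mathcal{M}|\nabla g|(x')\big),
\]
where $\mathcal{M}$ is the Hardy--Littlewood maximal function. On stationary
fields $\mathcal{M}$ is bounded in $L^{4}(\Omega)$, by Wiener's maximal ergodic
theorem. By H\"older's inequality and Lemma \ref{flow} the last line has norm
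at most $C\ell_{k}$. Thus
\[
\Vert\D_{k}f_{k}\Vert_{2}\leq\Vert\D_{k-1}f_{k-1}\Vert_{2}+C\ell_{k}^{h}.
\]
As $\D_{-1}f_{-1}=0$, we get $\Vert\D_{N}f_{N}\Vert_{2}\leq C$ for all $N$.

It remains to remove the truncation. By (A3), the probability that $\chi_{k}$
is not equal to one near a given point is smaller than any power of $\eps$,
uniformly in $k$. Hence $\Vert v-u^{N}\Vert_{4}\leq C+C\eps^{-1}\ell_{N}^{h}$.
For large $N$,
\[
\Vert\D f_{N}\Vert_{2}\leq\Vert\D_{N}f_{N}\Vert_{2}
+\Vert v-u^{N}\Vert_{4}\Vert\nabla f_{N}\Vert_{4}\leq C.
\]
Since $|B|\geq1$, (\ref{rescale}) and (\ref{var}) give
$\Lambda(\eps,0)\leq C\eps^{4}$. This is the upper bound.

\section{Auxiliary results on pairs of trajectories\label{aux}}

We keep the notation of section \ref{pairs}. Throughout, $r$ is admissible,
$s$ is a finite stopping time, and the pair starts at time $s$ from
$\F_{s}$-measurable points. Expectations, probabilities and $L^{p}$ norms are
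conditional on $\F_{s}$. Only (I) is used, so $r$ too may be
$\F_{s}$-measurable.

The idea is to compare the trajectories, during the life of an eddy, with the
straight lines
\[
\bar X_{t}=X_{s}+(t-s)u^{N}(s,X_{s}),\qquad
\bar Y_{t}=Y_{s}+(t-s)u^{N'}(s,Y_{s}),
\]
which are known at time $s$. Put $\bar R=\bar X-\bar Y$. For $k\leq N$ let
$Z$ be one plus $\tau_{k}^{-1/2}$ times the oscillation of $(W,W')$ on
$[s,s+2\tau_{k}]$; its moments are absolute constants. Since
$\sqrt{\nu\tau_{k}}\leq C\ell_{k}q_{k}$, the first bound in (\ref{holder})
shows that on this interval each particle moves by at most $C\ell_{k}Z$. The
second bound then gives
\begin{equation}
|X_{t}-\bar X_{t}|+|Y_{t}-\bar Y_{t}|\leq C\ell_{k}q_{k}Z,\qquad
s\leq t\leq s+2\tau_{k}. \label{dev}
\end{equation}

We first prove a crude diffusive estimate, which loses the factor
$M(r_{\ast})$.

\begin{lemma}
\label{crude}Let $\sigma$ be the first time after $s$ at which $|R|\geq2r$. For
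$p\geq2$ and $t>0$,
\[
\Big\Vert\sup_{t'\leq t}|R_{(s+t')\wedge\sigma}-R_{s}|\Big\Vert_{p}
\leq C_{p}\,rL\sqrt t.
\]
\end{lemma}

\pf The left side is at most $4r$, so we may assume $L\sqrt t\leq c$, with $c$
small. Let $\Gamma$ be the best constant in this range of $t$, over all $s$
and all initial points. It is finite, because the drift is bounded. The noise
contributes at most $C_{p}\sqrt{\nu t}\leq C_{p}rL\sqrt t$. By (\ref{delta}), a
layer with $\tau_{k}\geq t$ contributes at most $CrA_{k}\sqrt{\tau_{k}t}$.

If $\tau_{k}<t$, set $s_{j}=s+j\tau_{k}$ and
\[
\xi_{j}=1_{\sigma>s_{j}}\int_{s_{j+1}}^{s_{j+2}}
\delta_{k}(t',\bar X_{t'},\hat R_{t'})\,dt'.
\]
Here the straight lines start at time $s_{j}$, and $\hat R=\bar R$ if
$\ell_{k}\leq r$, while $\hat R=R_{s_{j}}$ if $\ell_{k}>r$. We have
$|\xi_{j}|\leq CrA_{k}\tau_{k}$. By (I), the $\xi_{j}$ with even $j$ are
martingale differences, and so are those with odd $j$. By Burkholder's
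inequality the maximal partial sum over $j\leq t/\tau_{k}$ has norm at most
$C_{p}rA_{k}\sqrt{\tau_{k}t}$. The first block and the last incomplete block
of the integral of $\delta_{k}$ satisfy the same bound.

It remains to estimate the error made in $\delta_{k}$, at a time
$t'<\sigma$, by replacing $(X,R)$ with $(\bar X,\hat R)$. By (\ref{delta}) and
(\ref{dev}) its norm is at most $C_{p}rA_{k}q_{k}$ if $\ell_{k}\leq r$. If
$\ell_{k}>r$ there is the further term $CA_{k}|R_{t'}-R_{s_{j}}|$, whose norm
is at most $C\Gamma rLA_{k}\sqrt{\tau_{k}}$. Integrating in time, summing over
$k$ by (\ref{sums}) and dividing by $rL\sqrt t$, we get
$\Gamma\leq C_{p}+Cc\,\Gamma$. For small $c$ this gives the claim. \fin

Set $\varpi(y)=(1+|y|/r)^{-6}$ if $r\geq\ell_{N}$, and $\varpi=1$ otherwise. If
$\rho=|R_{s}|>8r$, apply the lemma at the scale $\rho$, with $p$ large. Since
$L(\rho)\leq L(r)$, and $L(\rho)\leq L(r)(r/\rho)^{1/2-h}$ for $r\geq\ell_{N}$,
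we obtain
\begin{equation}
\PP\big(|R_{s+t}|\leq4r\big)\leq CL\sqrt t\;\varpi(R_{s})\qquad
\text{if }|R_{s}|>8r,\ L\sqrt t\leq2. \label{tail}
\end{equation}

\begin{lemma}
\label{drift}Let $G(y)$ be of class $C^{3}$, supported in $|y|\leq4r$, with
$|\nabla^{j}G|\leq r^{-j}$ for $j\leq3$. Put $F_{k}=\delta_{k}\cdot\nabla G$.
Let $\lambda_{k}=2\tau_{k}$ if $L\sqrt{\tau_{k}}\leq1$, and $\lambda_{k}=0$
otherwise. Then, with $t=s+\lambda_{k}$,
\[
\big|\E F_{k}(t,X_{t},R_{t})-(D_{k}:\nabla^{2}G)(R_{s})\big|
\leq e_{k}\,\varpi(R_{s}),
\]
for numbers $e_{k}$ which satisfy
$\sum_{k\leq N}e_{k}\leq o(1)\,r_{\ast}^{2h-1}$.
\end{lemma}

\pf By (\ref{delta}), everywhere and for $i+j\leq2$,
\begin{equation}
|\nabla_{x}^{i}\nabla_{y}^{j}F_{k}|\leq CA_{k}\ell_{k}^{-i}m_{k}^{-j}.
\label{Fb}
\end{equation}
Set $K=(\eps(r_{\ast}\wedge1))^{-\gamma}\geq\eps^{-\gamma}$. We distinguish two
groups of layers.

\emph{Layers with $\ell_{k}\geq Kr_{\ast}$.} Here both terms are small. We claim
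that $e_{k}=CLA_{k}\sqrt{\tau_{k}}$ will do. The term $D_{k}:\nabla^{2}G$ is at
most $C\ell_{k}^{2h-1}\leq e_{k}$ and vanishes for $|y|>4r$. If
$\lambda_{k}=0$, the same is true of $F_{k}$, because
$A_{k}\leq LA_{k}\sqrt{\tau_{k}}$. Let $\lambda_{k}=2\tau_{k}$. For
$|R_{s}|>8r$ the claim follows from (\ref{tail}). For $|R_{s}|\leq8r$, note
that $F_{k}(t,\bar X_{t},R_{s})$ has mean zero by (I), and differs from
$F_{k}(t,X_{t},R_{t})$ by at most
\[
CA_{k}\Big(\frac{|X_{t}-\bar X_{t}|}{\ell_{k}}
+\frac{|R_{t}-R_{s}|}{r}\wedge1\Big).
\]
By (\ref{dev}) and Lemma \ref{crude} at the scale $8r$, the bracket has mean at
most $C(q_{k}+L\sqrt{\tau_{k}})\leq CL\sqrt{\tau_{k}}$. This proves the claim.
By the choice of $\eta$, the sum of these $e_{k}$ is at most
\[
CM(r_{\ast})^{2}K^{h-1/2}r_{\ast}^{2h-1}=CK^{-(1-2h)/4}r_{\ast}^{2h-1}.
\]

\emph{Layers with $\ell_{k}<Kr_{\ast}$.} We drop the index from $\ell_{k}$,
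$m_{k}$, $q_{k}$, $\tau_{k}$. Since $\ell\leq K(r_{\ast}\wedge1)$, the choice of
$\gamma$ and $\eta$ gives $L\sqrt\tau\leq1$, so that $t=s+2\tau$, and
\begin{equation}
q\leq M_{k}^{2}q^{\beta}\leq(\eps\ell)^{\beta^{2}/2}\leq K^{-7}.
\label{small}
\end{equation}
We expand to one more order. The first Picard approximation of
$X_{t}-\bar X_{t}$ is
\[
\pi_{X}=\int_{s}^{t}\big(u^{N}(t',\bar X_{t'})-u^{N}(s,X_{s})\big)\,dt'
+\sqrt{2\nu}\,(W_{t}-W_{s}).
\]
Define $\pi_{Y}$ likewise, and $\pi_{R}=\pi_{X}-\pi_{Y}$. By (\ref{holder}) and
(\ref{dev}), $|X_{t}-\bar X_{t}-\pi_{X}|\leq C\ell q^{1+\beta}Z$, and the same
holds for $Y$. If $r\geq\ell_{N}$, then $\ell\leq Km$, and therefore
\begin{equation}
|R_{t}-\bar R_{t}|\leq CKmqZ,\qquad
|R_{t}-\bar R_{t}-\pi_{R}|\leq CK^{2}mq^{1+\beta}Z. \label{Rdev}
\end{equation}
If $r<\ell_{N}$, then $\nu=0$, $N'=N$, $m=r$, and
\[
\tau|\nabla u^{N}|+\tau\ell_{N}|\nabla^{2}u^{N}|\leq
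C\tau q_{N}/\tau_{N}\leq CKq.
\]
So $R$ and $\bar R$ stay within $CKq|R_{s}|$ of $R_{s}$. For $|R_{s}|>8r$ both
terms in the statement vanish. For $|R_{s}|\leq8r$ the Picard error is at most
$CKq\sup(|R-\bar R|+r|X-\bar X|/\ell_{N})\leq CK^{2}q^{2}r$, and (\ref{Rdev})
holds again. In every case, summing (\ref{delta}) over the layers at the scale
$r\vee|R_{s}|$,
\begin{equation}
|\bar R_{t'}-R_{s}|\leq CKq\,(r\vee|R_{s}|),\qquad s\leq t'\leq t.
\label{bar}
\end{equation}

By (\ref{Fb}) and Taylor's formula,
\begin{equation}
F_{k}(t,X_{t},R_{t})=\big(F_{k}+\pi_{X}\cdot\nabla_{x}F_{k}
+\pi_{R}\cdot\nabla_{y}F_{k}\big)(t,\bar X_{t},\bar R_{t})
+O\big(A_{k}K^{2}q^{1+\beta}Z^{2}\big). \label{taylor}
\end{equation}
As $5A_{k}q=M_{k}^{2}\ell^{2h-1}m/r$, by (\ref{small}) the remainder is
$o(1)\,\ell^{2h-1}(m/r)Z^{2}$. If $r\geq\ell_{N}$ and $|R_{s}|>8r$, then
$\bar R_{t}$ is outside the support of $G$ by (\ref{bar}), and only the
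remainder is left. By (\ref{Rdev}) it vanishes unless $Z\geq c|R_{s}|/r$, which
produces the factor $\varpi(R_{s})$.

Let then $|R_{s}|\leq8r$, and take expectations in (\ref{taylor}). The function
$F_{k}$ is linear in $u_{k}(t,\cdot)$. By (I), the term of order zero has mean
zero, and so have all the terms of order one, except those in which the
factor from $\pi_{X}$ or $\pi_{Y}$ is $u_{k}(t',\cdot)$ with $t'\geq s+\tau$.
In these the expectation is taken under the stationary law of $u_{k}$, with
the straight lines fixed. The terms in which the derivative falls on $u_{k}$
vanish too, since by stationarity and incompressibility
\[
\E\big[(u_{k}(t',x')\cdot\nabla)\,u_{k}(t,x)\big]
=-\E\big[(\operatorname{div}u_{k})(t',x')\,u_{k}(t,x)\big]=0
\]
for all $x,x'$. What remains is
\begin{equation}
\int_{t-\tau}^{t}\E\big[\delta_{k}(t',\bar X_{t'},\bar R_{t'})\otimes
\delta_{k}(t,\bar X_{t},\bar R_{t})\big]\,dt':\nabla^{2}G(\bar R_{t}).
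\label{mainterm}
\end{equation}
By (\ref{holder}) the straight lines move by at most $C\eps^{1-\eta}\ell$.
Hence $|\bar X-X_{s}|=o(1)\ell$ and $|\bar R-R_{s}|=o(1)m$; for $\ell>r$ the
latter comes from (\ref{bar}). By the $L^{2}$ form of (\ref{delta}), replacing
$(\bar X,\bar R)$ with $(X_{s},R_{s})$ changes (\ref{mainterm}) by at most
\[
o(1)\,\tau A_{k}^{2}M_{k}^{-2}=o(1)\,\ell^{2h-1}(m/r)^{2}.
\]
After this replacement (\ref{mainterm}) equals $(D_{k}:\nabla^{2}G)(R_{s})$, by
stationarity in time and the symmetry of $\nabla^{2}G$. So we can take
$e_{k}=o(1)\,\ell_{k}^{2h-1}m_{k}/r$, and (\ref{sums}) ends the proof. \fin

We can now remove the loss in Lemma \ref{crude}.

\begin{corollary}
\label{escape}Let $|R_{s}|\leq r$ and let $\sigma$ be the first time after $s$
at which $|R|=2r$. For every $t>0$,
\[
\E|R_{(s+t)\wedge\sigma}-R_{s}|^{2}\leq Cr^{2}
\Big(\frac{t}{\Theta(r_{\ast})}+o(1)\,t\,r_{\ast}^{2h-1}
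+\min\big(\eps^{1-\eta},L\sqrt t\,\big)\Big).
\]
\end{corollary}

\pf Take $G$ as in Lemma \ref{drift}, equal to $cr^{-2}|y-R_{s}|^{2}$ for
$|y|\leq2r$. By It\^o's formula,
\[
\E G(R_{(s+t)\wedge\sigma})=\E\int_{s}^{s+t}1_{t'<\sigma}
\Big(\sum_{k\leq N}F_{k}(t',X_{t'},R_{t'})+2\nu\Delta G(R_{t'})\Big)\,dt'.
\]
In the term with $F_{k}$ replace $1_{t'<\sigma}$ by
$1_{s\leq t'-\lambda_{k}<\sigma}$. The error is at most
$CA_{k}(\tau_{k}\wedge t)$, and by (\ref{sums}) these errors add up to at most
$C\min(\eps^{1-\eta},L\sqrt t)$. The new indicator is known at time
$t'-\lambda_{k}$, so we can apply Lemma \ref{drift} from that time. The claim
follows from (\ref{Dbound}). \fin

\end{document}
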